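\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\bP}{\mathbb P}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\wh}{\widehat}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Foliations with trivial first Chern class]{Algebraicity and decomposition of foliations with trivial first Chern class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction and main results}

\noindent Foliations with numerically trivial canonical bundle are expected to satisfy a version of the Beauville--Bogomolov theorem. The main obstacle is to produce algebraic leaves. A conjecture of Pereira and Touzet \cite{PT13}, in the form recalled in \cite{CCP}, predicts that on a compact K\"ahler manifold with pseudo-effective canonical bundle, a stable foliation with $c_1=0$ and $c_2\neq0$ has algebraic leaves. We prove this conjecture, with no assumption on the canonical bundle. Foliations are allowed to be singular, and we call a foliation \emph{algebraic} if it is induced by a meromorphic map to a compact complex variety.

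\begin{thm}\label{main}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$. Let $\cF\subset T_X$ be an $\omega$-stable foliation with $c_1(\cF)\cdot\omega^{n-1}=0$. Then $\cF$ is algebraic, or it is a Hermitian flat vector bundle. In particular, $\cF$ is algebraic if $c_2(\cF)\neq0$.
\end{thm}

\noindent For $X$ projective, the conjecture was proved by Druel in small rank \cite{Dr17,Dr18}, by H\"oring--Peternell \cite{HP19} when all the reflexive symmetric powers $\wh\Sym^k\cF^\star$ are stable, and by Campana--Cao--P\u aun \cite[Theorem 1.1]{CCP} when one of them, with $k\geq\mathrm{rk}\,\cF$, is stable. Langer \cite{La26} recently showed that $k=2$ suffices in the criterion of \cite{HP19}. These works proceed by showing that $\cF^\star$ is not pseudo-effective. Our next result determines exactly when this holds, and contains \cite[Theorem 1.2]{CCP}. Pseudo-effectivity is defined in Section \ref{sspsef}.

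\begin{thm}\label{psef}
Let $\cF$ be a polystable reflexive sheaf of degree zero on a compact K\"ahler manifold. Then $\cF^\star$ is pseudo-effective if and only if, for some $d\geq1$, the sheaf $\wh\Sym^d\cF^\star$ has a non-zero direct summand which is a Hermitian flat vector bundle.

If $\cF^\star$ is pseudo-effective and $\wh\Sym^k\cF^\star$ is stable for some $k\geq2$, then $\cF$ is Hermitian flat.
\end{thm}

\noindent For instance, a stable orthogonal bundle is always pseudo-effective. So Theorem \ref{main} needs a further argument, which uses the Lie bracket. When $\cF^\star$ is pseudo-effective, we construct a holomorphic geodesic flow along the leaves, in certain directions singled out by the holonomy group. We then show that these geodesics are algebraic.
\smallskip

\noindent We also obtain two decomposition theorems, with no stability hypothesis.

\begin{thm}\label{regular}
Let $\cF$ be a regular foliation with $c_1(\cF)=0$ on a compact K\"ahler manifold $X$. There is a finite \'etale cover $X_1\times X_2\to X$ on which $\cF$ becomes $T_{X_1}\boxplus\cG$, where $X_1$ is simply connected, $c_1(X_1)=0$, and $\cG\subset T_{X_2}$ is a regular foliation which is Hermitian flat as a vector bundle.
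\end{thm}

\begin{thm}\label{canonical}
Let $\cF$ be a foliation with canonical singularities and $c_1(\cF)=0$ on a projective manifold $X$. There is a finite \'etale cover $X_1\times X_2\to X$ on which $\cF$ becomes $T_{X_1}\boxplus\cG$, where $X_1$ is simply connected, $c_1(X_1)=0$, and $\cG\subset T_{X_2}$ is a foliation whose tangent sheaf is a numerically flat vector bundle.
\end{thm}

\noindent Regularity is automatic in Theorem \ref{regular} if $K_X$ is pseudo-effective, cf.\ \cite[Section 5]{LPT18}. In codimension one, these two statements are due to Touzet \cite{To08} and to Loray--Pereira--Touzet \cite{LPT18} respectively. Druel--Pereira--Pym--Touzet \cite{DPPT24} proved Theorem \ref{regular} in rank two on projective manifolds, and they describe the structure of the flat factor $\cG$.
\medskip

\noindent{\bf Organization of the paper.} Section 2 collects the results we quote. Among them, Theorems \ref{ou} and \ref{rc} come from recent preprints when $X$ is not projective. In Section 3 we prove Theorem \ref{psef} by a maximum principle, and in Section 4 we prove Theorem \ref{main}. Section 5 treats regular foliations; the new point there is that their leaves are amenable. Section 6 proves Theorem \ref{canonical} by an independent method, based on jets along the leaves. The last section contains an application to Poisson manifolds.

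\section{Holonomy, pseudo-effectivity and algebraic leaves}

\noindent Throughout, $(X,\omega)$ is a connected compact K\"ahler manifold of dimension $n$. Chern classes are real, $dd^c=i\partial\dbar$, and $\bP(V)$ is the space of lines in $V$.

\subsection{Holonomy}
Let $\cF$ be a polystable reflexive sheaf of degree zero and rank $r$. Fix an analytic set $Z$ of codimension at least two such that $\cF$ is locally free on $X_0:=X\setminus Z$.

\begin{thm}[{\cite[Theorems 2 and 3]{BS94}}]\label{bs}
The bundle $\cF|_{X_0}$ has a smooth Hermitian metric $h$ whose curvature satisfies $\Theta\wedge\omega^{n-1}=0$. Local sections on $X$ of the reflexive hull of $\cF^{\otimes a}\otimes(\cF^\star)^{\otimes b}$ have locally bounded norm.
\end{thm}

\noindent Let $V$ be the fiber of $\cF$ at a point of $X_0$, and let $\Hol\subset U(V)$ be the holonomy group of the Chern connection $\nabla$. Its Zariski closure $G\subset GL(V)$ is reductive (compare \cite{BK08}). Let $\fg\subset\mathrm{End}(V)$ be the complex span of the values of $\Theta$, transported to $V$ along all paths. By the Ambrose--Singer theorem, $\fg$ is the complexified Lie algebra of the restricted holonomy group. It is an ideal of $\mathrm{Lie}\,G$, normalized by $G$ and stable under the adjoint $a\mapsto a^*$.

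A $\Hol$-invariant subspace of a tensor space of $V$ defines a parallel, hence holomorphic, direct summand of the corresponding bundle on $X_0$. By Hartogs' theorem it extends to a direct summand of the reflexive tensor sheaf on $X$. If $\fg$ acts trivially on the subspace, this summand is a Hermitian flat vector bundle on $X$, because $\pi_1(X_0)=\pi_1(X)$. In particular, $V$ is irreducible if $\cF$ is stable, and $\cF$ is Hermitian flat if $\fg=0$.

\subsection{Pseudo-effectivity}\label{sspsef}
Let $Q$ be either $\bP(V)$ or a closed $G$-orbit in $\bP(V)$. Parallel transport of $Q$ gives a smooth fiber bundle $Y_0\subset\bP(\cF|_{X_0})$. It is connected, since $\Hol$ meets every component of $G$. The homogeneous ideal of $Q$ is $\Hol$-invariant. Hence $Y_0$ is a complex submanifold, and its closure in $\mathrm{Proj}\,\Sym\,\cF^\star$ is analytic. Let $Y$ be a K\"ahler resolution of this closure, isomorphic over $Y_0$. It comes with a map $p:Y\to X$ and a line bundle $\cO(1)$, dual on $Y_0$ to the tautological bundle.

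We say that $Q$ is \emph{pseudo-effective} if $\cO(1)+D$ is pseudo-effective for some real divisor $D$ supported on $p^{-1}(Z)$. We say that $\cF^\star$ is pseudo-effective if $\bP(V)$ is. The latter is the notion of \cite[Section 4]{Ou25}. It holds whenever the tautological bundle considered in \cite{CCP} is pseudo-effective.

\subsection{Algebraicity criteria}
The \emph{graph} $\Gamma_\cF\subset X\times X$ of a foliation of rank $r$ is the germ, along the diagonal of the regular locus, of the set of pairs lying in one plaque. It is a manifold of dimension $n+r$. The foliation is algebraic if and only if $\Gamma_\cF$ lies in a compact analytic set of dimension $n+r$, cf.\ \cite{Ou25}.

\begin{thm}[{\cite[Theorem 1.4]{Ou25}}]\label{ou}
A foliation $\cF$ on a compact K\"ahler manifold is algebraic if $\cF^\star$ is not pseudo-effective.
\end{thm}

\begin{thm}[{\cite[Corollary 1.5]{CaP25}}]\label{rc}
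A foliation on a compact K\"ahler manifold whose minimal slope with respect to $\omega$ is positive is algebraic, with rationally connected leaves.
\end{thm}

\noindent In the projective case these results go back to \cite{Bo01,CP19,Dr18}, and in rank one to \cite{Br06}. Recall also that if a foliation of degree zero is not semistable, then its maximal destabilizing subsheaf is closed under the bracket, for slope reasons. Theorem \ref{rc} therefore applies to that subsheaf.

\section{A maximum principle for the tautological bundle}

\noindent We keep the notation of Section 2. A non-zero vector $\xi\in V$ is called \emph{balanced} if $\langle a\xi,\xi\rangle=0$ for all $a\in\fg$.

\begin{prop}\label{key}
If $Q$ is pseudo-effective, then it contains the class of a balanced vector.
\end{prop}

\noindent For bundles on projective surfaces, positivity on homogeneous bundles attached to the holonomy group is studied by algebraic methods in \cite{La26}.

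\begin{proof}
Let $\theta$ be the curvature form of $\cO(1)$ on $Y_0$ for the metric induced by $h$.
\smallskip

\noindent$\bullet$ \emph{Growth.} There is a quasi-psh function $\varphi\not\equiv-\infty$ on $Y_0$ such that
\begin{equation}\label{growth}
\theta+dd^c\varphi\geq0,\qquad \varphi\leq C-C\log\dist(p(\cdot),Z).
\end{equation}
Indeed, write $D=\sum d_jD_j$, let $s_j$ be the section defining $D_j$, and let $|\cdot|_0$ be a smooth norm on $\cO(-1)$ over $Y$. A positive current in the class of $\cO(1)+D$ gives such a function, of the form
$$\varphi=\psi-\sum d_j\log|s_j|^2+\log\big(|\xi|_0^2/|\xi|_h^2\big)$$
with $\psi$ bounded above. Local generators of $\cF^\star$ generate $\cO(1)$ and have bounded norm by Theorem \ref{bs}, so $|\xi|_0\leq C|\xi|_h$. The terms $\log|s_j|^2$ are controlled by the \L ojasiewicz inequality. If $Z$ is empty, the distance is to be read as $1$.
\smallskip

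\noindent$\bullet$ \emph{A closed positive form.} The connection splits $T_{Y_0}$ into vertical and horizontal parts, and $\theta=\theta_v+\theta_{\rm hor}$. Here $\theta_v$ is the Fubini--Study form of the fibers, and $\theta_{\rm hor}=-\langle i\Theta\xi,\xi\rangle/|\xi|^2$ at the point $[\xi]$. We have $\theta_{\rm hor}\wedge p^\star\omega^{n-1}=0$. Hence, with $e=\dim Q$, the closed form
$$\Omega:=\theta^e\wedge p^\star\omega^{n-1}=\theta_v^e\wedge p^\star\omega^{n-1}$$
is positive and satisfies $\theta\wedge\Omega=0$. For a real function $f$ we have
$$i\partial f\wedge\dbar f\wedge\Omega=\tfrac1n|\partial_{\rm hor}f|^2\,d\mu,\qquad d\mu:=\theta_v^e\wedge p^\star\omega^n.$$

\noindent$\bullet$ \emph{The function $\varphi$ is parallel.} Put $u=e^{\delta\varphi}$, with $\delta>0$ so small that $u^2\leq C/\dist(p(\cdot),Z)$. Local regularization gives $dd^cu\geq-\delta u\theta$. Thus $u$ is quasi-psh and locally bounded, hence in $W^{1,2}_{\rm loc}$, and $dd^cu\wedge\Omega\geq0$. Let $\chi$ be a Lipschitz function with compact support in $X_0$. Testing against $\chi^2u$ and using Cauchy--Schwarz, we get
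$$\int_{Y_0}\chi^2|\partial_{\rm hor}u|^2d\mu\leq4\int_{Y_0}u^2|\partial\chi|^2d\mu .$$
Take $\chi=0$ where $\dist(\cdot,Z)\leq\ep$ and $\chi=1$ where $\dist(\cdot,Z)\geq2\ep$, with $|\partial\chi|\leq C/\ep$. The $2\ep$-neighborhood of $Z$ has volume $O(\ep^4)$, so the right-hand side is $O(\ep)$. Hence $\partial_{\rm hor}u=0$.

It follows that $u$ is invariant almost everywhere under the flows of horizontal lifts of vector fields. It is then invariant everywhere, because a quasi-psh function equals its essential upper limit at each point. So $\varphi$ has the same maximum on every fiber. The closed set $M$ where this maximum is attained is invariant under these flows, hence under all parallel transports.
\smallskip

\noindent$\bullet$ \emph{Conclusion.} At a point of $M$, the inequality $\theta+dd^c\varphi\geq0$ and the mean value inequality force $\theta\geq0$. Then $\theta_{\rm hor}$ is semi-positive with trace zero, so it vanishes. Thus $\langle\Theta\xi,\xi\rangle=0$ for every $[\xi]\in M$. Since $M$ is invariant under parallel transport, its points in $Q$ are classes of balanced vectors.
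\end{proof}

\begin{lemma}\label{algebraic}
The algebra $\fg$ is the Lie algebra of a connected reductive algebraic subgroup $G'\subset G$.
\end{lemma}

\begin{proof}
After a finite \'etale cover of $X$, we may assume that $G$ is connected. Let $\mathfrak z$ be the center of $\mathrm{Lie}\,G$. The ideal $\fg$ is the sum of $\fg\cap\mathfrak z$ and a semisimple ideal. It is therefore enough to show that the annihilator of $\fg$ in $\mathfrak z^\star$ is spanned by differentials of characters.

A character $\chi$ of $G$ occurs in a tensor space of $V$, so it defines a line bundle $L_\chi$ on $X$. The local weights of its metric are $\omega$-harmonic on $X_0$. They are bounded, by Theorem \ref{bs} applied to $L_\chi$ and its dual, so they extend smoothly. Thus the curvature $d\chi(\Theta)$ is a harmonic form on $X$. Consequently $\sum c_jd\chi_j$ vanishes on $\fg$ if and only if $\sum c_j\,c_1(L_{\chi_j})=0$. This condition on the $c_j$ is defined over $\mathbb Q$.
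\end{proof}

\begin{proof}[Proof of Theorem \ref{psef}]
Let $(\sigma_i)$ be a local unitary holomorphic frame of a flat summand of $\wh\Sym^d\cF^\star$. The $\sigma_i$ are sections of $\cO(d)$ on $Y$ with poles over $Z$. The weights $\frac1d\log\sum|\sigma_i|^2$ glue to a positively curved metric on $\cO(1)+D$, for a suitable $D$.

Conversely, if $\cF^\star$ is pseudo-effective, Proposition \ref{key} gives a balanced vector $\xi$. By the Kempf--Ness theorem \cite{KN79} the orbit $G'\xi$ is closed. Hence some $G'$-invariant homogeneous polynomial of degree $d\geq1$ does not vanish at $\xi$. The $\fg$-invariants of $\Sym^dV^\star$ then form a non-zero $\Hol$-invariant subspace, which gives the flat summand.

Assume in addition that $\wh\Sym^k\cF^\star$ is stable. Then $\Sym^kV$ and $V$ are irreducible. Let $(e_i)$ be an orthonormal basis of the Hermitian elements of $\fg$. The Casimir element $c=\sum e_i^2$ commutes with $\Hol$, so it acts by scalars on $V$ and on $\Sym^kV$. For a unit vector $v$,
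$$\langle c\,v^k,v^k\rangle=k\langle cv,v\rangle+k(k-1)\sum\langle e_iv,v\rangle^2 .$$
As $k\geq2$, the last sum does not depend on $v$. It vanishes at a balanced vector, hence everywhere. Therefore $\fg=0$.
\end{proof}

\section{Proof of the main result}

\noindent Let $\cF$ be as in Theorem \ref{main}, and let $Z$ be its singular set. We assume that $\cF$ is not Hermitian flat. Thus $V$ is irreducible and $\fg\neq0$. If there is no balanced vector, we conclude by Proposition \ref{key} and Theorem \ref{ou}. From now on we assume that there is one.

\subsection{Choice of an orbit}
As in the classical theory of $G$-structures, consider the map
$$\delta:V^\star\otimes\fg\to\Lambda^2V^\star\otimes V,\qquad \delta S(u,v)=S(u)v-S(v)u .$$
Its kernel $\fg^{(1)}$ is the first prolongation of $\fg$. The cone
$$N:=\{\xi\in V:\ S(\xi)\xi=0\text{ for all }S\in\fg^{(1)}\}$$
is algebraic and $G$-invariant.

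\begin{lemma}\label{linear}
Every balanced vector lies in $N$. No closed $G$-orbit in $\bP(V)$ contains the class of a balanced vector.
\end{lemma}

\begin{proof}
Let $\xi$ be balanced. For $a\in\fg$ we have $[a^*,a]\in\fg$, and therefore
\begin{equation}\label{norms}
|a\xi|=|a^*\xi| .
\end{equation}
Let $S\in\fg^{(1)}$ and $a=S(\xi)$. For all $v$ we have $\langle av,\xi\rangle=\langle S(v)\xi,\xi\rangle=0$. So $a^*\xi=0$, and $a\xi=0$ by \eqref{norms}.

Suppose that the orbit of $[\xi]$ is closed. Then a Borel subalgebra of $\mathrm{Lie}\,G$ fixes $[\xi]$. Its intersection $\mathfrak b$ with the ideal $\fg$ is a Borel subalgebra of $\fg$, so $\fg=\mathfrak b+\mathfrak b^*$. Since $\xi$ is a balanced eigenvector of $\mathfrak b$, we have $\mathfrak b\xi=0$, and $\mathfrak b^*\xi=0$ by \eqref{norms}. The vectors killed by $\fg$ form a $G$-invariant subspace, which is thus all of $V$. This contradicts $\fg\neq0$.
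\end{proof}

\noindent By the lemma $N\neq\{0\}$, so we can choose a closed $G$-orbit $Q\subset\bP(N)$. By the lemma and Proposition \ref{key}, $Q$ is not pseudo-effective. Let $p:Y\to X$ be the associated manifold.

\subsection{The geodesic foliation}

\begin{prop}\label{spray}
There is a holomorphic map $\cO(-1)\to T_{Y_0}$ whose composition with $dp$ is the tautological inclusion $\cO(-1)\subset p^\star\cF$.
\end{prop}

\begin{proof}
Let $\sigma:\Lambda^2V^\star\otimes V\to V^\star\otimes\fg$ be the map which inverts $\delta:(\fg^{(1)})^\perp\to\mathrm{Im}\,\delta$ and vanishes on $(\mathrm{Im}\,\delta)^\perp$. Then $1-\sigma\delta$ is the orthogonal projection of $V^\star\otimes\fg$ onto $\fg^{(1)}$. All these maps commute with $\Hol$, so they define parallel, holomorphic bundle maps on $X_0$. We use the same letters for the bundles associated with $\fg$ and $\fg^{(1)}$.

Since $\cF$ is closed under the bracket, the torsion
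$$\tau(u,v):=\nabla_uv-\nabla_vu-[u,v],\qquad u,v\in\cF,$$
is a smooth section of $\Lambda^2\cF^\star\otimes\cF$. Take a foliated chart and the frame $\partial/\partial z_1,\dots,\partial/\partial z_r$ of $\cF$. Write $\nabla_uv=u(v)+C(u)v$ for $u\in\cF$. Then $\tau(u,v)=C(u)v-C(v)u$. The $(0,1)$-form $\dbar C$ is the curvature with its $(1,0)$-argument restricted to $\cF$, so it has values in $\cF^\star\otimes\fg$. Put $B:=C-\sigma(\tau)$. Then
\begin{equation}\label{dbarB}
\dbar B=(1-\sigma\delta)\dbar C\quad\text{has values in }\fg^{(1)}.
\end{equation}

On the total space of $\cF|_{X_0}$, consider the smooth $(1,0)$ vector field
$$\mathcal S:=\sum_{i}\xi^i\frac{\partial}{\partial z_i}-\sum_k\big(B(\xi)\xi\big)^k\frac{\partial}{\partial\xi^k}.$$
It is the sum of the horizontal lift of $\xi$ and of the vertical vector $\sigma(\tau)(\xi)\xi\in\fg\xi$. Hence it is globally defined, and it is tangent to the punctured cone over $Y_0$. At the points of this cone, $\dbar\big(B(\xi)\xi\big)=(\dbar B)(\xi)\xi$ vanishes, by \eqref{dbarB} and because $Q\subset\bP(N)$. So the restriction of $\mathcal S$ to the cone is holomorphic. By homogeneity it induces the required map.
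\end{proof}

\noindent This map is a section over $X_0$ of the torsion-free coherent sheaf $p_\star(T_Y\otimes\cO(1))$. It extends to a section of the double dual, so it is meromorphic on $Y$. We obtain a foliation by curves $\cL$ on $Y$, regular on $Y_0$, with $\cL^\star\simeq\cO(1)+D$ for a divisor $D$ supported on $p^{-1}(Z)$. Since $Q$ is not pseudo-effective, Theorem \ref{ou} shows that $\cL$ is algebraic.

\subsection{Chains of geodesics}
Let $R\subset Y\times Y$ be an irreducible compact analytic set of dimension $\dim Y+1$ containing $\Gamma_\cL$. Consider the compact analytic set
$$W:=\{(a_i,b_i)_{1\leq i\leq r}\in R^r:\ p(b_i)=p(a_{i+1})\text{ for }i<r\}$$
and the map $\Psi:W\to X\times X$ given by $(p(a_1),p(b_r))$.

Fix $x\in X_0$. As $V$ is irreducible, there are lines $y_1,\dots,y_r\in p^{-1}(x)$ spanning $\cF_x$. Let $W^\circ\subset W$ be the germ at $(y_i,y_i)_i$ defined by $(a_i,b_i)\in\Gamma_\cL$ for all $i$. Both maps $\Gamma_\cL\to X_0$ are submersions. Hence $W^\circ$ is smooth, and its $r$ projections to $\Gamma_\cL$ are submersions. At a general point of $W^\circ$, each $(a_i,b_i)$ is therefore a smooth point of $R$, and $W$ coincides with $W^\circ$ nearby. So $W^\circ$ lies in an irreducible component $W'$ of $W$ of the same dimension.

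The leaves of $\cL$ project into leaves of $\cF$, so $\Psi(W^\circ)\subset\Gamma_\cF$. At the base point, the image of the differential of $\Psi|_{W^\circ}$ contains the tangent space of the diagonal and the lines $0\oplus y_i$. Its rank is thus $n+r$. By Remmert's theorem, $\Psi(W')$ is a compact analytic set of dimension $n+r$. It contains an open subset of $\Gamma_\cF$, hence all of it. Theorem \ref{main} is proved.\qed

\section{The decomposition theorem: the regular case}

\subsection{Amenability of the leaves}
It is conjectured in \cite[Section 3]{DPPT24} that the following statement holds for all regular foliations. We apply on a single leaf the Monge--Amp\`ere argument by which Demailly--Peternell--Schneider \cite{DPS93} bounded the growth of fundamental groups. Their volume comparison uses a cocompact group action, which is not available here; a weighted integration by parts takes its place.

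\begin{prop}\label{amenable}
Let $\cF$ be a regular foliation of rank $r\geq1$ on $X$ such that $\det\cF$ is nef. Then the image of $[\omega]^r$ in $H^r(X,\det\cF^\star)$ is non-zero.
\end{prop}

\begin{proof}
Let $L$ be a leaf, with the metric $\omega|_L$. It is complete and has bounded geometry, because $X$ is covered by finitely many foliated charts. Fix $\ep>0$. By nefness there is $f\in C^\infty(X)$ with $\mathrm{Ric}(\omega|_L)+dd^cf\geq-\ep\omega$ on $L$. By Cheng--Yau \cite[Theorem 4.4]{CY80}, the equation
$$(\omega+dd^c\varphi)^r=e^{\ep\varphi-f}\omega^r$$
has a smooth solution on $L$, bounded together with its first and second derivatives, such that $\omega_\ep:=\omega+dd^c\varphi$ is uniformly equivalent to $\omega$. We have
$$\mathrm{Ric}(\omega_\ep)=\mathrm{Ric}(\omega|_L)+dd^cf-\ep(\omega_\ep-\omega)\geq-\ep\omega_\ep .$$
Let $\rho$ be the $\omega_\ep$-distance to a point of $L$. By Bishop's theorem, the ball $\{\rho<t\}$ has volume $O(e^{t\sqrt{(2r-1)\ep}})$. Hence, with $a:=2\sqrt{r\ep}$, the function
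$$w:=\exp(-a\rho+a^2\varphi)$$
is integrable on $L$.

In what follows, gradients, integrals and the Riemannian Laplacian $\Delta$ refer to $\omega$. Almost everywhere,
$$|\nabla\rho|^2\leq\mathrm{tr}_\omega\,\omega_\ep=r+\tfrac12\Delta\varphi .$$
We multiply by $w$ and integrate by parts. This is legitimate since $L$ is complete, $w$ and $|\nabla w|$ are integrable, and $\nabla\varphi$ and $\Delta\varphi$ are bounded. We get
\begin{align*}
\int|\nabla\rho|^2w&\leq r\int w+\frac a2\int\langle\nabla\rho,\nabla\varphi\rangle w-\frac{a^2}2\int|\nabla\varphi|^2w\\
&\leq r\int w+\frac12\int|\nabla\rho|^2w-\frac{3a^2}8\int|\nabla\varphi|^2w .
\end{align*}
Thus $\int|\nabla\rho|^2w\leq2r\int w$ and $a^2\int|\nabla\varphi|^2w\leq3r\int w$. By Cauchy--Schwarz,
\begin{equation}\label{folner}
\int_L|\nabla w|\leq4a\sqrt r\int_Lw=8r\sqrt\ep\int_Lw .
\end{equation}

Suppose that the image of $[\omega]^r$ vanishes. Restricting a smooth $\dbar$-primitive from $X$ to $L$, we obtain a bounded $(r,r-1)$-form $\eta$ on $L$ with $d\eta=\omega^r$. Then
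$$\int_Lw\,\omega^r=-\int_Ldw\wedge\eta\leq C\int_L|\nabla w|,$$
with $C$ independent of $\ep$. This contradicts \eqref{folner} for small $\ep$.
\end{proof}

\subsection{Polystability}
The next lemma is taken from \cite[Section 5]{LPT18} and \cite[Section 3]{DPPT24}. We recall its proof, because we need it without assuming integrability. We use that holomorphic forms with values in a Hermitian flat line bundle are closed.

\begin{lemma}\label{split}
Let $\cE\subset T_X$ be saturated of rank $s$, with $c_1(\cE)=0$. Assume that the image of $[\omega]^s$ in $H^s(X,\det\cE^\star)$ is non-zero. Then $\cE$ is a subbundle, and $T_X=\cE\oplus\cE'$ for a foliation $\cE'$.
\end{lemma}

\begin{proof}
Let $v\in H^0(X,\Lambda^sT_X\otimes\det\cE^\star)$ define $\cE$. The harmonic representative of $\iota_v\omega^s$ is the conjugate of a non-zero holomorphic $s$-form $\alpha$ with values in the flat bundle $\det\cE$. So
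$$\int_X\alpha\wedge\iota_v\omega^s\wedge\omega^{n-s}=\int_X\alpha\wedge\bar\alpha\wedge\omega^{n-s}\neq0 .$$
The first integrand is a constant multiple of $\alpha(v)\omega^n$. Hence the holomorphic function $\alpha(v)$ is a non-zero constant, and $\cE$ is a subbundle. The map
$$T_X\to\Lambda^{s-1}\cE^\star\otimes\det\cE\simeq\cE,\qquad u\mapsto(\iota_u\alpha)|_\cE,$$
is an isomorphism on $\cE$. Its kernel $\cE'$ is also the kernel of its $s$-th exterior power, which is a closed form with values in $\det\cE$. So $\cE'$ is integrable.
\end{proof}

\begin{prop}\label{poly}
A regular foliation $\cF$ with $c_1(\cF)=0$ is polystable. Each stable summand is a regular foliation with $c_1=0$, and has a complementary foliation in $T_X$.
\end{prop}

\begin{proof}
First, $\cF$ is semistable for every K\"ahler class. Otherwise, by Theorem \ref{rc}, a very general point lies on a rational curve tangent to $\cF$. Such a curve is free, so $T_X$ has positive degree on it. But $\cF$ has degree zero on it, and so has $T_X/\cF$, which is flat along the leaves by Bott's connection. This is a contradiction.

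Let $\cE\subset\cF$ be saturated, of $\omega$-degree zero and rank $0<s<r$. On the K\"ahler cone, the function $\gamma\mapsto c_1(\cE)\cdot\gamma^{n-1}$ has a maximum at $[\omega]$. Differentiating gives $c_1(\cE)\cdot[\omega]^{n-2}=0$, so $c_1(\cE)=0$ by the hard Lefschetz theorem.

By Proposition \ref{amenable} and Lemma \ref{split}, $T_X=\cF\oplus\cF'$ for a foliation $\cF'$. Let $\alpha$ be the $r$-form with values in $\det\cF$ given by the projection to $\cF$. Let $v$ define $\cE$, and put $\beta:=\iota_v\alpha$. This is a non-zero holomorphic $(r-s)$-form with values in a Hermitian flat line bundle, so it is closed. Its kernel, generically $\cE\oplus\cF'$, is integrable. Intersecting with $\cF$, we see that $\cE$ is integrable.

Write $\omega=\omega_1+\omega_2$, where the $(1,0)$-parts of $\omega_1$ and $\omega_2$ lie in $\cF^\star$ and $\cF'^\star$ respectively. Both forms are $\dbar$-closed. Since $\beta$ involves only $\cF^\star$, there are non-zero constants $c,c'$ such that
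$$\beta\wedge\omega^{n-r+s}=c\,\beta\wedge\omega_1^s\wedge\omega_2^{n-r}=c'\,\alpha\wedge\iota_v\omega^s\wedge\omega_2^{n-r}.$$
If $\iota_v\omega^s$ were $\dbar$-exact, the integral of $\beta\wedge\bar\beta\wedge\omega^{n-r+s}$ would vanish, which is absurd. So Lemma \ref{split} applies to $\cE$. In particular $\cE$ is a direct summand of $T_X$, hence of $\cF$. The proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{regular}}
We argue by induction on $n$, and we may assume that $\cF$ is not Hermitian flat. By Proposition \ref{poly}, it has a stable summand $\cE$ which is not Hermitian flat. By Theorem \ref{main}, $\cE$ is algebraic. As $\cE$ is regular, its general leaf is compact. This leaf has trivial holonomy, since holonomy preserves the meromorphic first integrals.

We now quote \cite[Theorems 1.4 and 3.9]{DPPT22}: if a regular foliation on a compact K\"ahler manifold has a complementary foliation and a compact leaf with finite holonomy, then the pair becomes a suspension on a finite \'etale cover. So we may assume that $X=(L\times M)/\Pi$. Here $L$ is a leaf of $\cE$, $M$ is simply connected, $\Pi$ acts diagonally, and $\cE$ is induced by $T_L$. The bundle $\cE$ is still not Hermitian flat, because its Hermite--Einstein metric pulls back to the cover.

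We have $c_1(L)=0$. The group $\Pi$ preserves the class of $\omega$ on $L$, and hence the unique Ricci-flat metric in this class. The universal cover of $L$ is an isometric product $\mathbb C^k\times X_1$, with $X_1$ compact and simply connected \cite{Be83}. The group $\pi_1(X)$ acts diagonally on $X_1\times\mathbb C^k\times M$, by holomorphic isometries on the first two factors. Since $\cE$ is not Hermitian flat, $\dim X_1>0$.

The isometry group of $X_1$ is finite, so a subgroup of finite index of $\pi_1(X)$ acts trivially on $X_1$. The corresponding cover is a product $X_1\times X'$, on which $T_{X_1}\subset\cF$. As $\cF$ is integrable, it equals $T_{X_1}\boxplus\cG'$ for a regular foliation $\cG'$ on $X'$ with $c_1(\cG')=0$. We conclude by applying the induction hypothesis to $\cG'$.\qed

\section{The decomposition theorem: the projective case}

\noindent In this section $X$ is projective, $H$ is a very ample line bundle, and $\cF$ is a foliation of rank $r\geq1$ with regular locus $X_0$. We call $\cF$ \emph{purely transcendental} if no positive-dimensional algebraic subvariety through a very general point is tangent to $\cF$.

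\subsection{Jets along the leaves}
The following statement is in the spirit of Bost's criterion \cite{Bo01}. Its proof uses the differentiation argument of Ein--K\"uchle--Lazarsfeld \cite{EKL95}.

\begin{prop}\label{jets}
Let $\cF$ be purely transcendental, and let $\Lambda\geq1$ be an integer. There are arbitrarily large $m$ such that $H^0(X,H^m)$ generates the jets of order $\Lambda m$ along the leaf at a general point.
\end{prop}

\begin{proof}
Put $k=2\Lambda l$, where $l$ is so large that
\begin{equation}\label{binom}
\binom{l+r+1}{r+1}>\binom{k+l+r}{r}.
\end{equation}
Let $B\subset X_0$ be a plaque through a very general point. For $x\in B$, let $K_j(x)\subset H^0(X,H^l)$ consist of the sections whose restriction to $B$ vanishes to order at least $j$ at $x$. For $j\leq k+l$, these spaces form holomorphic vector bundles $K_j$ over the complement $B_0$ of a proper analytic subset. Consider the analytic set
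$$S:=\{(x,y)\in B_0\times B:\ f(y)=0\text{ for all }f\in K_k(x)\}.$$
Choose $x\in B_0$, very general in $X$, such that every component of $S$ through $(x,x)$ contains the diagonal.
\smallskip

\noindent$\bullet$ \emph{The point $x$ is an isolated common zero of $K_k(x)$ on $B$.} If not, some component $S'$ of $S$ strictly contains the diagonal. Let $x'\mapsto f_{x'}$ be a local holomorphic section of $K_{k+l}$. The function $F(x',y)=f_{x'}(y)$ vanishes to order at least $k+l$ on the diagonal. So its derivatives in $x'$ of order at most $l$ are sections of $K_k$, and they vanish on $S'$. At a general point, $S'$ is smooth and submerses onto the second factor, so the $x'$-directions span its normal space. Hence $F$ has multiplicity greater than $l$ at such points, and by semicontinuity at all points of $S'$. In particular, there is an irreducible germ of curve $c\subset B$ through $x$ along which every $f\in K_{k+l}(x)$, restricted to $B$, vanishes to order greater than $l$.

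The Zariski closure $\Sigma$ of $c$ is not tangent to $\cF$. Choose $y\in c$ at which $\Sigma$ is smooth and $T_y\Sigma\not\subset\cF_y$. Choose algebraic vector fields $v_1,\dots,v_q\in\cF$ near $y$ which give a basis of $\cF_y/(\cF_y\cap T_y\Sigma)$, and trivialize $H$ near $y$. For $f\in K_{k+l}(x)$, the iterated derivatives of $f$ of order at most $l$ along the $v_i$ are regular functions vanishing on $c$. They therefore vanish on $\Sigma$.

The flows of the $v_i$ starting from $\Sigma$ sweep out a germ of submanifold $M$ at $y$, of dimension $\dim(T_y\Sigma+\cF_y)\geq r+1$. We have just seen that $f|_M$ vanishes to order greater than $l$ at $y$. But $H^l$ generates $l$-jets on $X$, hence on $M$. So $K_{k+l}(x)$ has codimension at least $\binom{l+r+1}{r+1}$. By definition its codimension is at most $\binom{k+l+r}{r}$, which contradicts \eqref{binom}.
\smallskip

\noindent$\bullet$ \emph{Generation of jets.} Trivialize $H$ at $x$ by a global section. Let $R_j\subset\cO_{B,x}$ be the image of $H^0(X,H^j)$, so that $R_iR_j\subset R_{i+j}$. The ideal $I$ generated by $K_k(x)\subset R_l$ has finite colength and lies in $\mathfrak m_x^k$. Thus $\cO_{B,x}=R_{l_1}+I$ for some $l_1$. Since $I^j$ is generated by elements of $R_{jl}$, induction gives
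$$\cO_{B,x}=R_{l_1+jl}+I^{j+1}.$$
So for $m=l_1+jl$, the jets of order $k(j+1)-1$ are generated at $x$, hence at a general point. This order is at least $\Lambda m$ for large $j$.
\end{proof}

\subsection{Purely transcendental foliations}

\begin{thm}\label{transc}
A purely transcendental foliation $\cF$ with $c_1(\cF)=0$ on a projective manifold is a numerically flat vector bundle.
\end{thm}

\begin{proof}
By Theorem \ref{rc}, $\cF$ is $H$-semistable. By Mehta--Ramanathan, after replacing $H$ by a multiple, $\cF$ is semistable on a general complete intersection curve of $|H|$. Let $d=H^n$. Let $b(j,t)$ be the generic rank of the evaluation map of
$$E_{j,t}:=H^0(X,\wh\Sym^j\cF^\star\otimes H^t).$$
Call a point of $X_0$ \emph{good} if all these evaluation maps have their generic rank there. A very general point is good.
\smallskip

\noindent$\bullet$ \emph{An upper bound.} We claim that
\begin{equation}\label{upper}
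\dim E_{j,t}\leq b(j,t)N(t),\qquad N(t)=d\,t^n/n!+O(t^{n-1}),
\end{equation}
with $N(t)$ independent of $j$. Take a flag $X\supset X^1\supset\dots\supset X^{n-1}=C\ni x$ of general complete intersections of $|H|$, with $C\subset X_0$, $\cF|_C$ semistable and $x$ good. By successive division and restriction, a non-zero section has a vector $\nu\in\mathbb N^n$ of vanishing orders along the flag, and a leading coefficient in the fiber at $x$.

Near $x$, all the sections take values in one subbundle of rank $b(j,t)$. So the leading coefficients lie in a fixed space of that dimension. The section obtained on $C$ is a section of the semistable bundle $\Sym^j\cF^\star\otimes H^{t-\nu_1-\dots-\nu_{n-1}}|_C$, and hence
$$\nu_n\leq d\,(t-\nu_1-\dots-\nu_{n-1}).$$
Let $N(t)$ be the number of such $\nu$. Filtering $E_{j,t}$ lexicographically by $\nu$ gives \eqref{upper}.
\smallskip

\noindent$\bullet$ \emph{A lower bound.} Let $m$ and $k=\Lambda m$ be as in Proposition \ref{jets}, and put $\rho=\binom{k+r}r$. The bundle $J$ on $X_0$ of $k$-jets of $H^m$ along the leaves has rank $\rho$. It is filtered with quotients $\Sym^j\cF^\star\otimes H^m$ for $j\leq k$, and it contains $\cO_{X_0}^{\oplus\rho}$. Let $A\geq1$ be an integer and $t=(A+1)m$. Twisting $J$ by $H^{Am}$ and using Hartogs' theorem, we get
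\begin{equation}\label{lower}
\rho\,h^0(X,H^{Am})\leq\sum_{j\leq k}\dim E_{j,t}\leq N(t)\sum_{j\leq k}b(j,t).
\end{equation}

\noindent$\bullet$ \emph{Restriction to curves.} Let $C'$ be the normalization of a compact curve which lies in the locally free locus of $\cF$ and passes through a good point. We claim that $\cF^\star|_{C'}$ is nef. Let $\mu_1\geq\dots\geq\mu_r$ be its Harder--Narasimhan slopes, with multiplicity, and suppose that $\mu_r<0$. Put $e=\deg H|_{C'}$.

The slopes of $\Sym^j\cF^\star\otimes H^t|_{C'}$ are the numbers $\alpha\cdot\mu+te$, for $\alpha\in\mathbb N^r$ with $|\alpha|=j$. Global sections lie in the step of the filtration with non-negative slopes. Hence
$$\sum_{j\leq k}b(j,t)\leq\#\{\alpha\in\mathbb N^r:\ |\alpha|\leq k,\ \alpha\cdot\mu\geq-te\}.$$
The region $\alpha\cdot\mu<0$ occupies a positive fraction $2\eta$ of the standard simplex. So the right-hand side is at most $(1-\eta)\rho$ when $k$ and $k/t=\Lambda/(A+1)$ are large.

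Choose $A$ with $A^n>(1-\eta)(A+1)^n$, then choose $\Lambda$ large, and let $m\to\infty$. Now \eqref{lower} gives $A^n\leq(1-\eta)(A+1)^n$, a contradiction.
\smallskip

\noindent$\bullet$ \emph{Conclusion.} A reflexive sheaf on $X$ is locally free in codimension two. On a very general complete intersection surface, $\cF^\star$ is therefore a vector bundle which is nef on all curves outside a countable family, that is, almost nef. An almost nef bundle with $c_1=0$ on a projective manifold is numerically flat \cite[Theorem 1.8]{HP19}. Thus $c_2(\cF)\cdot H^{n-2}=0$. Finally, a semistable reflexive sheaf with $c_1=0$ and $c_2\cdot H^{n-2}=0$ is a numerically flat vector bundle \cite[Theorem 2]{Si92}.
\end{proof}

\subsection{Proof of Theorem \ref{canonical}}
The reduction to Theorem \ref{transc} is due to Druel \cite{Dr21}, and we recall it. A foliation is \emph{uniruled} if a general point lies on a rational curve tangent to it. We use three known facts about foliations on projective manifolds.
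\begin{enumerate}
\item[(a)] A foliation which is not uniruled has pseudo-effective canonical class \cite{CP19}.
\item[(b)] A foliation with $c_1=0$ has canonical singularities if and only if it is not uniruled \cite[Corollary 3.8]{LPT18}, \cite[Proposition 4.22]{Dr21}.
\item[(c)] An algebraic foliation with $c_1=0$ and canonical singularities becomes the tangent bundle of a factor on a finite \'etale cover which is a product \cite[Theorem 1.5]{Dr21}. (The cover there is quasi-\'etale, hence \'etale in our case.)
\end{enumerate}

The foliation $\cF$ is the pull-back of a purely transcendental foliation $\mathcal H$ by a rational map $\phi:X\dashrightarrow B$ with connected fibers, cf.\ \cite[Section 2]{LPT18}. Let $\cA\subset\cF$ be the foliation induced by $\phi$. Neither $\cA$ nor $\mathcal H$ is uniruled. So, taking $B$ smooth, $K_\cA$ and $K_{\mathcal H}$ are pseudo-effective.

By flattening, we may assume that $\phi$ becomes an equidimensional morphism on a normal birational model of $X$. On this model, $d\phi$ induces a generic isomorphism $\cF/\cA\to\phi^\star\mathcal H$ defined in codimension one. Taking determinants and pushing down to $X$, we see that $K_\cF-K_\cA$ is pseudo-effective. Since $K_\cF\equiv0$, we get $K_\cA\equiv0$.

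By (b) and (c), a finite \'etale cover of $X$ is a product $X_1\times X_2$ with $\cA=T_{X_1}$ and $c_1(X_1)=0$. Then $\cF=T_{X_1}\boxplus\cG$, where $\cG$ is purely transcendental and $c_1(\cG)=0$. By Theorem \ref{transc}, $\cG$ is numerically flat. After a further cover, $X_1$ is the product of a simply connected manifold and a torus \cite{Be83}. We move the torus into $X_2$ and its tangent bundle into $\cG$.\qed

\section{An application and a few comments}

\noindent Proposition \ref{amenable} also settles \cite[Conjecture 1.6]{DPPT24}, by the reduction proposed in that article.

\begin{cor}
Let $\pi$ be a holomorphic Poisson structure on a compact K\"ahler manifold $X$, and let $2k$ be the minimal dimension of a symplectic leaf. Then $h^{2j,0}(X)\neq0$ for all $j\leq k$. In particular, $\pi$ has a zero if $h^{2,0}(X)=0$.
\end{cor}

\begin{proof}
Assume $k\geq1$. Let $W$ be a minimal non-empty closed Poisson subvariety of the locus where $\pi$ has rank $2k$. It is smooth, because its singular set is also Poisson. Its symplectic foliation is regular, with determinant trivialized by $\pi^k$. By Proposition \ref{amenable}, the class of $\iota_{\pi^k}\omega^{2k}$ in $H^{2k}(W,\cO_W)$ is non-zero. Up to a constant, this class is the restriction of $\kappa^k$, where $\kappa=[\iota_\pi\omega^2]\in H^2(X,\cO_X)$. Hence $\kappa^j\neq0$ for $j\leq k$, and we conclude by Hodge symmetry.
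\end{proof}

\noindent Theorem \ref{main} allows at the same time a non-projective manifold and a singular foliation, whereas each of Theorems \ref{regular} and \ref{canonical} allows only one of the two. We have not proved Theorem \ref{canonical} for compact K\"ahler manifolds or for klt varieties. The first extension would require an analytic substitute for the count \eqref{lower}.

\end{document}
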